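\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{ex}[theo]{Example}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\ind}{\mathop{\rm ind}}
\newcommand{\dist}{\mathop{\rm dist}}

\begin{document}

\title{Stable spectral intervals and the generic spectral type of Schr\"odinger operators on $\ZZ^d$, $d\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Avila and Damanik recently proved that a generic bounded potential on $\ZZ$ yields pure point spectrum, with a Cantor set as essential spectrum. We show that both properties fail generically in every dimension $d\ge4$. For an open and dense set of potentials in $\ell^\infty(\ZZ^d)$ the spectrum contains an interval, and for a generic potential the interior of the spectrum is non-empty and free of eigenvalues. The proof uses low, wide barriers to build a four-dimensional topological insulator inside an arbitrary background potential.

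Combining this with a many-barriers criterion, we find, arbitrarily close to any almost periodic potential, an open set of potentials whose generic element has an interval of purely singular continuous spectrum. Dimensions two and three remain open.
\end{abstract}

\section{Introduction} \label{sec1}

A basic question about any class of Schr\"odinger operators is which spectral type is typical. For bounded potentials on $\ZZ^d$, a natural meaning of ``typical'' is Baire genericity in $\ell^\infty(\ZZ^d)$. In dimension one the question was settled this year by Avila and Damanik \cite{AD}: a generic potential has pure point spectrum, and its essential spectrum is a Cantor set. This differs from the product topology, where singular continuous spectrum is generic \cite{Simon,AD}.

We know of no corresponding result for $d\ge2$. Several classes of examples behave as in one dimension. Pure point spectrum occurs in all dimensions for strong disorder \cite{AM} and for certain limit-periodic potentials \cite{Poschel}. Cantor spectrum occurs for some separable almost periodic potentials \cite{DFG}, and it is generic in a class of monotone quasi-periodic potentials \cite{KPS}.

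Our main result is that the theorem of \cite{AD} is reversed for $d\ge4$. Every bounded potential can be changed slightly so that its spectrum contains an interval in which no further small perturbation opens a gap. Consequently, the potentials with nowhere dense spectrum form a nowhere dense set, and those with pure point spectrum form a meagre set. Precise statements are in Section~\ref{sec2} and proofs in Section~\ref{sec3}. Section~\ref{sec4} discusses the limits of these results, including the cases $d=2,3$, which we do not settle.

The method starts from an idea of Janas, Naboko and Stolz \cite{JNS}, who build on \cite{CT,BCH,KMP}. A region in which the energy lies outside the local spectrum is a barrier. A Combes--Thomas estimate shows that a wide barrier nearly decouples its two sides, whatever the operator does there. In \cite{JNS} barriers separate consecutive intervals and force localization. We first use them to insulate a network of long wires from each other. The estimate is uniform in the length of the wires, so the network can be made so large that an arbitrarily small potential at its junctions controls it. We then tune the network to imitate an operator which an index theorem prevents from having a gap.

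That operator is known. It is the real form of the lattice Dirac operator with a domain wall \cite{GJK}. Dimension four is the first in which real operators carry a non-zero strong invariant \cite{Kitaev}; see \cite{Price} for lattice models, \cite{PSB,Kubota} for the stability of boundary spectrum, and \cite{LW} for a related obstruction for complex operators on $\ZZ^2$. Imitating one operator by another through thin tubes and graph minors is an idea of Colin de Verdi\`ere \cite{CdV1,CdV2}, and our connectors resemble the mediator gadgets of \cite{OT}. What is new here is that the imitation can be carried out by an arbitrarily small scalar perturbation of an arbitrary potential.

In Section~\ref{sec5} we return to the original use of barriers and prove a version of the criterion of \cite{JNS} on $\ZZ^d$. It is applied in Section~\ref{sec6} to produce intervals of singular continuous spectrum.

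\section{Stable intervals in the spectrum} \label{sec2}

Let $|x|$ be the $\ell^1$-norm on $\ZZ^d$ and write $x\sim y$ if $|x-y|=1$. Potentials are real and bounded, and $\ell^\infty(\ZZ^d)$ denotes the space of potentials with the supremum norm. We consider
\begin{equation} \label{eqH}
(H_V\psi)(x) = -\sum_{y\sim x}\psi(y) + V(x)\psi(x)
\end{equation}
on $\ell^2(\ZZ^d)$. The sign of the hopping term is immaterial, since multiplication by $(-1)^{|x|}$ reverses it. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{theo} \label{thm1}
Let $d\ge4$, $V\in\ell^\infty(\ZZ^d)$ and $\varepsilon>0$. There are a potential $V'$ with $\|V'-V\|_\infty\le\varepsilon$, a non-empty open interval $I$ and $\varepsilon'>0$ such that
\[
I\subset\sigma(H_{V'+W}) \quad\mbox{whenever}\quad \|W\|_\infty\le\varepsilon'.
\]
Thus the spectrum contains an interval for an open and dense set of potentials.
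\end{theo}

\begin{theo} \label{thm2}
Let $d\ge4$. For generic $V\in\ell^\infty(\ZZ^d)$, the interior of $\sigma(H_V)$ is non-empty and contains no eigenvalue of $H_V$. In particular, the potentials for which $H_V$ has pure point spectrum form a meagre set.
\end{theo}

Nothing is assumed about $V$ in Theorem~\ref{thm1}. It may vanish identically, or it may be a sample of a strongly disordered Anderson model. It is known that localization can be destroyed by a generic rank-one perturbation \cite{Gordon,DMS}. By \cite{AD}, in one dimension it is restored by a generic small bounded perturbation. Theorem~\ref{thm2} says that this does not happen for $d\ge4$.

Both theorems follow from a more precise result for recurrent potentials, which is also needed in Section~\ref{sec6}. Call $V$ \emph{uniformly recurrent} if for every finite $\Lambda\subset\ZZ^d$ and every $\eta>0$ there is $R$ such that each ball of radius $R$ contains a point $x$ with $|V(y+x)-V(y)|<\eta$ for all $y\in\Lambda$. Almost periodic potentials have this property.

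A bounded operator on $\ell^2(X)$, $X\subset\ZZ^d$, has \emph{finite range} if its matrix elements vanish when $|x-y|$ exceeds some constant. It is \emph{local} if it is a norm limit of operators of finite range. We use the same terms on $\ell^2(\ZZ^4;\CC^n)$. The local operators form a unital $C^*$-algebra, so inverses and continuous functions of self-adjoint local operators are local.

\begin{theo} \label{thm3}
Let $d\ge4$, let $V$ be uniformly recurrent and $E_0=\inf\sigma(H_V)$. For every $\varepsilon>0$ there are a potential $V'$ with $\|V'-V\|_\infty\le\varepsilon$ and $\varepsilon'>0$ such that
\[
E_0\in\sigma(H_{V'}+B)
\]
for all local self-adjoint $B$ with $\|B\|\le\varepsilon'$.
\end{theo}

\section{Proofs of Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3}} \label{sec3}

\subsection{Decay in a barrier and elimination of sites}

The restriction of an operator to a set $\Omega$ means its compression to $\ell^2(\Omega)$. The following Combes--Thomas estimate is proved as in \cite[Theorem~2.1(b)]{JNS}: only the real part of the conjugation error has to be small.

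\begin{lemma} \label{lemCT}
Let $A$ be the restriction of some $H_V$ to $\Omega\subset\ZZ^d$ and suppose that $A\ge\lambda>0$. Define $\gamma>0$ by $2d(\cosh\gamma-1)=\lambda/2$. Then
\begin{equation} \label{eqCT}
0\le A^{-1}(x,y)\le \frac2\lambda\, e^{-\gamma|x-y|},\qquad x,y\in\Omega.
\end{equation}
\end{lemma}

\noindent{\em Proof:} For large $t$, the operator $t-A$ has non-negative entries and norm at most $t-\lambda$. The series $A^{-1}=\sum_n t^{-n-1}(t-A)^n$ gives the lower bound.

Let $\phi=\min\{|\cdot-y|,N\}$ and $A_\gamma=e^{\gamma\phi}Ae^{-\gamma\phi}$. The operator ${\rm Re}\,A_\gamma-A$ connects only nearest neighbours, with entries of modulus at most $\cosh\gamma-1$. Hence ${\rm Re}\,A_\gamma\ge\lambda/2$ and $\|A_\gamma^{-1}\|\le2/\lambda$. Take the $(x,y)$ entry with $N\ge|x-y|$. \hfill$\Box$

\medskip

By (\ref{eqCT}), the matrix $A^{-1}$ also inverts $A$ on bounded functions.

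We call a local self-adjoint operator $A$ \emph{$\varepsilon$-rigid} if $A+B$ is non-invertible for all local self-adjoint $B$ with $\|B\|\le\varepsilon$. We call it \emph{rigid} if this holds for some $\varepsilon>0$. Theorem~\ref{thm3} asserts that $H_{V'}-E_0$ is rigid.

Suppose that $X$ is the disjoint union of $X_1$ and $X_2$, and that the block $A_{22}$ of $A$ is invertible. To \emph{eliminate} $X_2$ means to pass to the Schur complement $A_{11}-A_{12}A_{22}^{-1}A_{21}$ on $\ell^2(X_1)$. It is local, and it is invertible if and only if $A$ is.

\begin{lemma} \label{lemrigid}
Let $A$ be local and self-adjoint.

(a) If $A$ is within distance $\varepsilon/2$ of an $\varepsilon$-rigid operator, then $A$ is $\varepsilon/2$-rigid.

(b) If $J$ is local and invertible and $J^*AJ$ is $\varepsilon$-rigid, then $A$ is $\varepsilon\|J\|^{-2}$-rigid.

(c) If the Schur complement is $\varepsilon$-rigid, then $A$ is $\varepsilon'$-rigid, where $\varepsilon'>0$ depends only on $\varepsilon$ and on upper bounds for $\|A\|$ and $\|A_{22}^{-1}\|$.
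\end{lemma}

\noindent{\em Proof:} Parts (a) and (b) follow from the definition. For (c), let $B$ be local and self-adjoint with $\|B\|\le(2\|A_{22}^{-1}\|)^{-1}$ and $\|B\|\le1$. Then $X_2$ can be eliminated from $A+B$. The Schur complement changes by a local self-adjoint operator of norm at most $C\|B\|$, where $C$ depends only on the two bounds. \hfill$\Box$

\subsection{A rigid real operator on $\ZZ^4$}

\begin{proposi} \label{propmodel}
There is a $\frac12$-rigid operator $h$ on $\ell^2(\ZZ^4;\CC^8)$ whose matrix is real and symmetric, has only finitely many different entries, and connects only sites at distance at most one.
\end{proposi}

\noindent{\em Proof:} Let $\gamma_0,\dots,\gamma_4$ be anticommuting Hermitian $4\times4$ matrices with square one. Let $D$ be the nearest neighbour operator on $\ell^2(\ZZ^4;\CC^4)$ with Fourier symbol $\sum_{j=0}^4 y_j(k)\gamma_j$, where
\[
y_0(k)=3-\sum_{j=1}^4\cos k_j,\qquad y_j(k)=\sin k_j\quad(1\le j\le4).
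\]
With $t_j=1-\cos k_j\ge0$ one finds $\sum_j y_j^2=1+\sum_{i\ne j}t_it_j$. Hence $D^2\ge1$. The normalized map $y:{\mathbb T}^4\to S^4$ takes the value $(-1,0,0,0,0)$ only at the regular point $k=0$, so it has degree $\pm1$.

Identifying $\CC^4$ with $\RR^8$ turns $D$ into a real symmetric matrix $\hat D$. As an operator on $\ell^2(\ZZ^4;\CC^8)$ it equals $D\oplus\overline D$, up to a constant unitary change of basis in $\CC^8$. Let $\Pi$ be the projection onto the sites with $x_4>0$ and put
\[
h=\Pi\hat D\Pi+(1-\Pi).
\]

For a continuous map $F:S^3\to SU(2)$, denote also by $F$ the multiplication by $F(x/\|x\|_2)$, acting on an additional tensor factor $\CC^2$. Its value at $x=0$ is taken to be $1$. Operators of finite range commute with $F$ modulo compact operators, and hence so do local operators. For a local projection $P$ we can therefore define
\[
\ind(P,F):=\mbox{Fredholm index of } 1+P(F-1).
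\]
It is invariant under homotopies of $F$ and under norm continuous deformations of $P$. For invertible local self-adjoint $T$, let $P_T$ be the spectral projection for $(-\infty,0)$.

Take $F_0(\omega)=\omega_4+i\sum_{j=1}^3\omega_j\sigma_j$, with the Pauli matrices $\sigma_j$. After Fourier transformation, $P_D$ projects onto the sections of a bundle $\cal L$ over ${\mathbb T}^4$. The operator $P_DF_0P_D$ becomes a pseudodifferential operator of order zero with the symbol class of the chiral Dirac operator twisted by $\cal L$. By the Atiyah--Singer theorem \cite{AS}, its index is $\pm\int_{{\mathbb T}^4}{\rm ch}({\cal L})$. Now $\cal L$ is the pullback of a half-spinor bundle of $S^4$, for which $\int{\rm ch}=\pm1$, under a map of degree $\pm1$. Thus $\ind(P_D,F_0)=\pm1$; see also \cite{PSB}. Since $\overline{F_0}=\sigma_2F_0\sigma_2$, complex conjugation gives $\ind(P_{\overline D},F_0)=\ind(P_D,F_0)$. Therefore
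\begin{equation} \label{eqind}
\ind(P_{\hat D},F_0)=\pm2.
\end{equation}

Suppose that $(T-T')(F-1)$ is compact, with $T,T'$ local, self-adjoint and invertible. Then $(f(T)-f(T'))(F-1)$ is compact for polynomials $f$, because $F$ commutes with $T$ and $T'$ modulo compact operators. The same follows for continuous $f$. Hence $\ind(P_T,F)=\ind(P_{T'},F)$.

The map $F_0$ is homotopic to maps $F_+$ and $F_-$ such that $F_\pm=1$ outside the cap $\{\pm\omega_4>1/2\}$. Both $(h-\hat D)(F_+-1)$ and $(h-1)(F_--1)$ have finite rank. Assume that $h+B$ is invertible for some local self-adjoint $B$ with $\|B\|\le1/2$. As $\hat D+tB$ is invertible for $0\le t\le1$,
\[
\ind(P_{h+B},F_0)=\ind(P_{h+B},F_+)=\ind(P_{\hat D+B},F_+)=\ind(P_{\hat D},F_0).
\]
On the other hand, $1+B$ is positive, so
\[
\ind(P_{h+B},F_0)=\ind(P_{h+B},F_-)=\ind(P_{1+B},F_-)=0.
\]
This contradicts (\ref{eqind}). \hfill$\Box$

\subsection{Networks with uncontrolled conductances}

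Let ${\cal G}=({\cal V},{\cal E})$ be a subgraph of the nearest neighbour graph of $\ZZ^d$, not necessarily induced. For bounded positive weights $a=(a_e)_{e\in\cal E}$, define $\Delta_a\ge0$ on $\ell^2({\cal V})$ by
\[
\langle f,\Delta_af\rangle=\sum_{e=\{x,y\}\in\cal E}a_e|f(x)-f(y)|^2.
\]
In our application the weights are dictated by the background potential and cannot be chosen. The next result shows that a potential on the vertices can compensate for this.

\begin{proposi} \label{propnet}
For $d\ge4$ there is a subgraph $\cal G$ of $\ZZ^d$ without isolated vertices that has the following property. For every $K\ge1$ there are $C_K,\varepsilon_K>0$ such that, for all weights $a_e\in[K^{-1},K]$, some real $v$ on $\cal V$ with $\|v\|_\infty\le C_K$ makes $\Delta_a+v$ $\varepsilon_K$-rigid.
\end{proposi}

\noindent{\em Proof:} Write $h=(h_{\alpha\beta})$ with indices $\alpha\in\ZZ^4\times\{1,\dots,8\}$. Let $x(\alpha)\in\ZZ^4\times\{0\}\subset\ZZ^d$ be the position of $\alpha$. Give $\alpha=(x,i)$ a colour $n(\alpha)\in\{0,\dots,M-1\}$, $M=8\cdot3^4$, that encodes $i$ and $x$ modulo $3$. Let $Q_y=My+\{0,\dots,M-1\}^d$.

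Let $Z^0_\alpha$ be the set of points in $\bigcup_{\|y-x(\alpha)\|_\infty\le1}Q_y$ that have at least $d-1$ coordinates congruent to $n(\alpha)$ modulo $M$. This is a connected grid of line segments. The sets $Z^0_\alpha$ are pairwise disjoint. For different colours this holds because $2(d-1)>d$, and for equal colours because the cubes involved are different.

Let $\alpha\ne\beta$ and $h_{\alpha\beta}\ne0$. The two colours differ, say $n=n(\alpha)<n'=n(\beta)$. Choose a shortest lattice path from
\[
Mx(\alpha)+(n,n,\dots,n,n')\in Z^0_\alpha\qquad\mbox{to}\qquad Mx(\alpha)+(n,n',\dots,n',n')\in Z^0_\beta.
\]
It lies in $Q_{x(\alpha)}$ and has length $(d-2)(n'-n)\ge2$. Along it, the first and last coordinates are congruent to $n$ and $n'$. Hence its interior points belong to none of the grids. Any point of the path determines $x(\alpha)$, $n$ and $n'$, and so determines $\alpha$ and $\beta$. Different paths are therefore disjoint.

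Call the last interior point of each path a \emph{connector}, and add the other interior points to $Z^0_\alpha$. This produces disjoint connected sets $Z_\alpha$ of uniformly bounded size. The connector $m$ of the pair $\{\alpha,\beta\}$ has two neighbours on its path, $p_m\in Z_\alpha$ and $q_m\in Z_\beta$. The vertices of $\cal G$ are the connectors and the points of $Z=\bigcup Z_\alpha$. Its edges are the lattice edges inside each $Z_\alpha$ and the edges $\{m,p_m\}$, $\{m,q_m\}$. Fix a point $o_\alpha$ in each $Z_\alpha$.

Let weights be given and let $\tau>0$ be small. For a connector $m$ as above, let $a'$ and $a''$ be the weights of its edges. Choose $v(m)$ so that the diagonal entry of $\Delta_a+v$ at $m$ is
\[
s_m=-\frac{a'a''}{\tau h_{\alpha\beta}}.
\]
Eliminating the connectors creates the entry $-a'a''/s_m=\tau h_{\alpha\beta}$ between $p_m$ and $q_m$, together with some diagonal terms. We can thus choose $v$ on $Z$ so that the Schur complement is exactly
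\[
A=\Delta_Z+\tau\tilde h.
\]
Here $\Delta_Z$ is the direct sum of the weighted Laplacians of the $Z_\alpha$. The real symmetric matrix $\tilde h$ has the entry $h_{\alpha\beta}$ at $(p_m,q_m)$ and $(q_m,p_m)$, the entry $h_{\alpha\alpha}$ at $(o_\alpha,o_\alpha)$, and no other entries. In particular, $\langle 1_{Z_\alpha},\tilde h1_{Z_\beta}\rangle=h_{\alpha\beta}$ for all $\alpha,\beta$.

Define $J$ on $\ell^2(Z)$ by $J\delta_{o_\alpha}=1_{Z_\alpha}$ and $J\delta_x=\delta_x$ for all other $x$. It is bounded, invertible and of finite range. Split $Z$ into the points $o_\alpha$ and the rest. Since $\Delta_Z1_{Z_\alpha}=0$,
\[
J^*AJ=\begin{pmatrix}\tau h&O(\tau)\\ O(\tau)&\Delta_Z'+O(\tau)\end{pmatrix},
\]
where $\Delta_Z'$ is the restriction of $\Delta_Z$ to $Z\setminus\{o_\alpha\}_\alpha$. As the $Z_\alpha$ are connected and of bounded size, $\Delta_Z'$ has a positive lower bound depending only on $K$ and $d$. A second elimination gives $\tau h+O(\tau^2)$.

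The point $o_\alpha$ is at bounded distance from $Mx(\alpha)$, so locality has the same meaning on $\{o_\alpha\}_\alpha$ as on $\ZZ^4\times\{1,\dots,8\}$. By Proposition~\ref{propmodel}, the last operator is $\tau/4$-rigid for a sufficiently small $\tau=\tau(K,d)$. Fix this $\tau$ and apply Lemma~\ref{lemrigid}. All norms involved, including $\|v\|_\infty$, are bounded in terms of $K$ and $d$. \hfill$\Box$

\subsection{Wires separated by barriers}

The following is the central step.

\begin{proposi} \label{propwire}
Let $d\ge4$ and $U\in\ell^\infty(\ZZ^d)$. Suppose that $H_Uu=0$ for a function $u$ with $b^{-1}\le u\le b$, where $b\ge1$. Then for every $\varepsilon>0$ there is a potential $U'$ with $\|U'-U\|_\infty\le\varepsilon$ such that $H_{U'}$ is rigid.
\end{proposi}

\noindent{\em Proof:} Fix $\delta>0$ with $(e^\delta-1)\|U\|_\infty\le\varepsilon/2$, and let $L$ be a large integer. The constants $C,K,\lambda,\gamma$ below depend only on $d$, $b$ and $\delta$. In particular, they do not depend on $L$.

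\medskip

{\em Step 1: The barrier.} Take $\cal G$ from Proposition~\ref{propnet}. For $e=\{x,y\}\in\cal E$, let the \emph{wire} $w_e$ be the set of the $L+1$ lattice points on the segment from $Lx$ to $Ly$. Put
\[
T=\bigcup_{e\in\cal E}w_e,\qquad S=L{\cal V}\subset T,\qquad \rho(x)=\dist(x,T),\qquad \Psi=ue^{-\delta\rho}.
\]
Define $U_1(x)=\sum_{y\sim x}\Psi(y)/\Psi(x)$, so that $H_{U_1}\Psi=0$. We have $U(x)=\sum_{y\sim x}u(y)/u(x)$, and $\rho$ is $1$-Lipschitz. Hence
\begin{equation} \label{eqU1}
\|U_1-U\|_\infty\le(e^\delta-1)\|U\|_\infty\le\varepsilon/2.
\end{equation}
For finitely supported $F$, summation by parts gives
\begin{equation} \label{eqgs}
\langle\Psi F,H_{U_1}\Psi F\rangle=\sum_{\{x,y\}:\,x\sim y}\Psi(x)\Psi(y)|F(x)-F(y)|^2.
\end{equation}

Suppose that $F=0$ on $T$. For $x\notin T$ choose a shortest path $x=x_0,x_1,\dots,x_{\rho(x)}$ to $T$. Then $\rho(x_k)=\rho(x)-k$, so that $\Psi(x)^2\le b^4e^{-2\delta k}\Psi(x_k)\Psi(x_{k+1})$. The Cauchy--Schwarz inequality yields
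\[
\Psi(x)^2|F(x)|^2\le2b^4\sum_{k<\rho(x)}(k+1)^2e^{-2\delta k}\,\Psi(x_k)\Psi(x_{k+1})|F(x_k)-F(x_{k+1})|^2.
\]
A given edge equals $\{x_k,x_{k+1}\}$ for at most $2(2k+1)^d$ starting points $x$. We sum over $x$ and use (\ref{eqgs}). This shows that the restriction of $H_{U_1}$ to $\ZZ^d\setminus T$ is bounded below by some $\lambda>0$. So the whole complement of the wires is a barrier, uniformly in $L$.

\medskip

{\em Step 2: Eliminating the barrier.} Let $\Gamma$ be the operator on $\ell^2(T)$ obtained from $H_{U_1}$ by eliminating $\ZZ^d\setminus T$. By Lemma~\ref{lemCT}, its off-diagonal entries are non-positive and decay exponentially, and $\Gamma(p,q)\le-1$ if $p\sim q$. Since $\Psi$ is a bounded solution that equals $u$ on $T$, the remark after Lemma~\ref{lemCT} gives $\Gamma u=0$.

Therefore $\Lambda:=u\Gamma u$ has zero row sums, and
\[
\langle F,\Lambda F\rangle=\sum_{\{p,q\}\subset T}c(p,q)|F(p)-F(q)|^2,
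\]
where $c(p,q)=-u(p)u(q)\Gamma(p,q)$ satisfies
\begin{equation} \label{eqc}
0\le c(p,q)\le Ce^{-\gamma|p-q|},\qquad c(p,q)\ge b^{-2}\ \mbox{ if }p\sim q.
\end{equation}

\medskip

{\em Step 3: Eliminating the wires.} By (\ref{eqc}) and the Poincar\'e inequality on each wire, the restriction of $\Lambda$ to $T\setminus S$ is at least $(bL)^{-2}$. Eliminate $T\setminus S$ and regard the result $\Lambda_S$ as an operator on $\ell^2({\cal V})$. For real $f$,
\begin{equation} \label{eqmin}
\langle f,\Lambda_Sf\rangle=\min\{\langle F,\Lambda F\rangle:\ F\in\ell^2(T),\ F(Lx)=f(x)\mbox{ for }x\in\cal V\}.
\end{equation}
We claim that there are weights $a_e\in[K^{-1},K]$ such that
\begin{equation} \label{eqapprox}
0\le L\Lambda_S-\Delta_a\le C/L.
\end{equation}

For $e=\{x,y\}$ consider the bilinear form
\[
q_e(F,F')=\sum_{\{p,q\}\subset w_e}c(p,q)(F(p)-F(q))(F'(p)-F'(q)).
\]
Let $g_e$ minimize $q_e(g,g)$ subject to $g(Lx)=0$ and $g(Ly)=1$. Then $0\le g_e\le1$. Put $a_e=Lq_e(g_e,g_e)$. Keeping only nearest neighbour terms gives $a_e\ge b^{-2}$. The linear trial function and (\ref{eqc}) give $a_e\le C$. Two wires share at most one point, so the forms $q_e$ involve disjoint sets of pairs. The lower bound in (\ref{eqapprox}) now follows from (\ref{eqmin}).

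For the upper bound we need
\begin{equation} \label{eqg}
g_e(p)\le C|p-Lx|/L,\qquad 1-g_e(p)\le C|p-Ly|/L,\qquad p\in w_e.
\end{equation}
Let $s=g_e(p)$ and $\phi=\min\{g_e,s\}$. As $\phi-sg_e$ vanishes at both ends of the wire, minimality of $g_e$ gives $q_e(g_e,\phi)=sa_e/L$. Comparing term by term, $q_e(\phi,\phi)\le q_e(g_e,\phi)$. Summing the increments of $\phi$ from $Lx$ to $p$, we obtain
\[
s^2\le b^2|p-Lx|\,q_e(\phi,\phi)\le b^2|p-Lx|\,sa_e/L.
\]
This is the first inequality in (\ref{eqg}). The second follows by symmetry.

Now insert $F=f(x)+(f(y)-f(x))g_e$ on $w_e$ into (\ref{eqmin}). Pairs lying in a common wire contribute exactly $L^{-1}\langle f,\Delta_af\rangle$. Any other pair has $p\in w_e$ and $q\in w_{e'}$ with $e\ne e'$. There are two cases.

If $e$ and $e'$ share a vertex $z$, then $|p-q|=|p-Lz|+|q-Lz|$. By (\ref{eqg}),
\[
|F(p)-F(q)|\le C\,\frac{|p-q|}{L}\,\max_{e\cup e'}|f|.
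\]
By (\ref{eqc}), all such pairs together contribute at most
\[
CL^{-2}\|f\|^2\sum_{i,j\ge0}(i+j)^2e^{-\gamma(i+j)}\le CL^{-2}\|f\|^2.
\]

If $e$ and $e'$ are disjoint, then $|p-q|\ge L$. These pairs contribute at most
\[
Ce^{-\gamma L/2}\|F\|^2\le CLe^{-\gamma L/2}\|f\|^2\le CL^{-2}\|f\|^2.
\]
This proves (\ref{eqapprox}).

\medskip

{\em Step 4: Tuning the junctions.} Let $v$ be given by Proposition~\ref{propnet} for the weights $a$. Define
\[
W(Lx)=\frac{v(x)}{L\,u(Lx)^2}\quad(x\in{\cal V}),\qquad W=0\ \mbox{ outside }S.
\]
Since $K$ does not depend on $L$, we can fix $L$ so large that $\|W\|_\infty\le b^2C_K/L\le\varepsilon/2$ and that the right hand side of (\ref{eqapprox}) is at most $\varepsilon_K/2$. Then $L\Lambda_S+v$ is rigid by Lemma~\ref{lemrigid}(a).

Adding $W$ to $U_1$ changes neither of the two eliminated blocks, and it replaces $\Lambda_S$ by $\Lambda_S+v/L$. By Lemma~\ref{lemrigid}(b) and (c), $H_{U_1+W}$ is rigid. In view of (\ref{eqU1}), $U'=U_1+W$ has the required properties. \hfill$\Box$

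\subsection{Proofs of Theorems~\ref{thm3} and \ref{thm1}}

It remains to produce the solution $u$. At the bottom of the spectrum there are positive solutions, but they need not be bounded above and below. A small change of the potential repairs this.

\begin{lemma} \label{lempos}
Let $V$ be uniformly recurrent, $E_0=\inf\sigma(H_V)$ and $\eta>0$. There are a potential $U$ with $\|U-(V-E_0)\|_\infty\le5\eta$ and a bounded function $u\ge1$ with $H_Uu=0$.
\end{lemma}

\noindent{\em Proof:} Put $H=H_V-E_0\ge0$ and $G=3\eta(H+\eta)^{-1}$. By Lemma~\ref{lemCT}, $G$ is bounded and order preserving on bounded functions.

Take a finitely supported unit vector of energy less than $\eta/2$ for $H$ and translate it. Uniform recurrence gives $R$ such that the restriction of $H$ to any ball of radius $R$ has lowest eigenvalue in $[0,\eta]$.

Let $\phi\ge0$ be a corresponding eigenfunction for the ball centred at $x$. We normalize it by $\max\phi=1$ and extend it by zero. In the ball, the eigenvalue equation gives $\phi(z)\le C\phi(y)$ for $z\sim y$, with $C=1+\|V-E_0\|_\infty$. Hence $\phi(x)\ge C^{-R}$. Outside the ball $H\phi\le0$, so $(H+\eta)\phi\le2\eta\phi$ everywhere. It follows that $G\phi\ge\frac32\phi$, and therefore
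\[
(G^N1)(x)\ge(G^N\phi)(x)\ge(3/2)^NC^{-R}.
\]

Choose $N$ such that the right hand side is at least $1$, and put $u=\sum_{n=1}^NG^n1$. Then $u$ is bounded, $u\ge1$, and
\[
0\le(H+\eta)u=3\eta\sum_{n=0}^{N-1}G^n1\le3\eta(1+u)\le6\eta u.
\]
Thus $|Hu|\le5\eta u$, and we can take $U=V-E_0-(Hu)/u$. \hfill$\Box$

\medskip

Theorem~\ref{thm3} follows from Lemma~\ref{lempos} with $\eta=\varepsilon/10$ and Proposition~\ref{propwire} with $\varepsilon/2$, on setting $V'=U'+E_0$.

\medskip

We turn to Theorem~\ref{thm1}. The pointwise limits of translates $V(\cdot+x_n)$ with $|x_n|\to\infty$ form a non-empty, translation invariant set which is compact in the product topology. It contains a minimal subset. By Birkhoff's theorem, every point of a minimal set is uniformly recurrent \cite[Chapter~1]{Furst}. Let $\tilde V=\lim V(\cdot+x_n)$ be such a point. Passing to a subsequence, we may assume that the balls $B_n=\{x:|x-x_n|\le n\}$ are disjoint.

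Theorem~\ref{thm3} provides $\tilde V'$, $E_0$ and $\varepsilon_1>0$ such that $\|\tilde V'-\tilde V\|_\infty\le\varepsilon$ and $E_0\in\sigma(H_{\tilde V'+W})$ whenever $\|W\|_\infty\le\varepsilon_1$. Define
\[
V'=V+(\tilde V'-\tilde V)(\cdot-x_n)\ \mbox{ on }B_n,\qquad V'=V\ \mbox{ elsewhere}.
\]

Let $\|W\|_\infty\le\varepsilon_1$. Along a subsequence, $W(\cdot+x_n)$ converges pointwise to some $\tilde W$ with $\|\tilde W\|_\infty\le\varepsilon_1$. The corresponding translates of $H_{V'+W}$ converge strongly to $H_{\tilde V'+\tilde W}$. Hence
\[
E_0\in\sigma(H_{\tilde V'+\tilde W})\subset\sigma(H_{V'+W}).
\]
Adding constants to $W$, we obtain Theorem~\ref{thm1} with $\varepsilon'=\varepsilon_1/2$ and $I=(E_0-\varepsilon',E_0+\varepsilon')$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm2}}

By Theorem~\ref{thm1}, it suffices to show that generically there is no eigenvalue in the interior of the spectrum. This part of the argument works in every dimension. We use the following theorem of Gordon \cite{Gordon} and del Rio, Makarov and Simon \cite{DMS}.

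\medskip

{\em If $A$ is bounded and self-adjoint with cyclic vector $\varphi$, then for a dense $G_\delta$ set of real $t$ the operator $A+t\langle\varphi,\cdot\rangle\varphi$ has no eigenvalue in $\sigma(A)$.}

\medskip

The vectors $\delta_x$ need not be cyclic on $\ZZ^d$, so a preparatory lemma is needed. Its proof is in the spirit of \cite{JL}. Let $\mu_{V,x}$ be the spectral measure of $H_V$ and $\delta_x$.

\begin{lemma} \label{lemsupp}
Let $x\in\ZZ^d$ and let $J$ be an open interval that meets $\sigma(H_V)$. Then $\mu_{V',x}(J)>0$ for some $V'$ arbitrarily close to $V$.
\end{lemma}

\noindent{\em Proof:} Choose $y$ with $\mu_{V,y}(J)>0$. Suppose that $\mu_{V+t\delta_y,x}(J)=0$ for all small real $t$, including $t=0$. Let $G_{xy}(z)$ be the Green function of $H_V$. It is positive for large negative $z$, so it does not vanish identically on either half-plane.

For small $t\ne0$, the difference of the diagonal Green functions of $H_V$ and $H_{V+t\delta_y}$ at $x$ is
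\[
\phi_t=\frac{G_{xy}^2}{t^{-1}+G_{yy}}.
\]
By assumption, $\phi_t$ extends holomorphically to $\Omega=(\CC\setminus\RR)\cup J$. The identity
\[
\phi_t^{-1}-\phi_s^{-1}=(t^{-1}-s^{-1})\,G_{xy}^{-2}
\]
shows that $G_{xy}^2$ is meromorphic on $\Omega$, and then so is $G_{yy}$.

Since $\mu_{V,y}(J)>0$, the function $G_{yy}$ has a pole in $J$. In a small punctured disc around this pole, $G_{xy}^2$ has no zeros, while $G_{yy}$ takes the value $-1/t$ for all small $t\ne0$. Thus $\phi_t$ has a pole in $\Omega$, a contradiction. \hfill$\Box$

\medskip

Let $J$ be a non-degenerate compact interval with rational endpoints. The set ${\cal C}_J=\{V:J\subset\sigma(H_V)\}$ is closed. If ${\cal O}_J$ denotes its interior, then ${\cal C}_J\setminus{\cal O}_J$ is nowhere dense. For $x\in\ZZ^d$ and $n\ge1$, let
\[
{\cal N}_{J,x,n}=\{V\in{\cal O}_J:\ \mu_{V,x}(\{E\})\ge1/n\mbox{ for some }E\in J\}.
\]
As $\mu_{V,x}$ is weakly continuous in $V$, this set is relatively closed in ${\cal O}_J$. We claim that it is nowhere dense.

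For each open interval $J'\subset J$ with rational endpoints, the condition $\mu_{V,x}(J')>0$ is open. By Lemma~\ref{lemsupp} it is dense in ${\cal O}_J$. By Baire's theorem, the potentials with $J\subset{\rm supp}\,\mu_{V,x}$ are therefore dense in ${\cal O}_J$. For such a potential, apply the theorem quoted above in the cyclic subspace of $\delta_x$. It gives arbitrarily small $t$ for which $\mu_{V+t\delta_x,x}$ has no atom in $J$. This proves the claim.

If $H_V$ has an eigenvalue in the interior of its spectrum, then $V$ belongs to one of the countably many nowhere dense sets ${\cal C}_J\setminus{\cal O}_J$ and ${\cal N}_{J,x,n}$. This proves the first assertion of Theorem~\ref{thm2}. The second follows because an open interval contained in the spectrum has a non-zero spectral projection. \hfill$\Box$

\section{Optimality of the results} \label{sec4}

Theorem~\ref{thm2} cannot exclude eigenvalues altogether, since an isolated eigenvalue of finite multiplicity survives all small perturbations. The next example shows that part of the essential spectrum may also remain nowhere dense.

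\begin{ex} \label{ex1}
{\rm Let $Y=\{(2^n,0,\dots,0):n\ge1\}$ and $V=-(2d+3)1_Y$. Consider $H=H_{V+W}$ with $\|W\|_\infty<1$. The restriction of $H$ to $Y$ is at most $-2d-2$, so $H$ has essential spectrum below $-2d-1$.

Fix $E<-2d-1$. The complement of $Y$ is a barrier for $H-E$ and can be eliminated. By Lemma~\ref{lemCT}, the result is a diagonal operator plus a Hilbert--Schmidt operator. A change of $W$ on $Y$ is simply added to the diagonal. An arbitrarily small change therefore makes the diagonal invertible, and then $E\notin\sigma_{ess}(H)$. This is an open condition on $W$.

Letting $E$ run through the rationals, we find that for generic $W$ in the unit ball the spectrum contains no interval below $-2d-1$. So the essential spectrum of a generic operator need not lie in the closure of the interior of the spectrum. The example also shows that the recurrence assumption in Theorem~\ref{thm3} cannot simply be dropped.}
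\end{ex}

Some restriction on the dimension is necessary, because Theorems~\ref{thm1} and \ref{thm2} are false for $d=1$ by \cite{AD}. Dimension four enters through Proposition~\ref{propmodel}. On $\ZZ^2$ the analogue of $F_0$ is a scalar phase $F$. For real $P$ one then has $\ind(P,F)=\ind(P,\overline F)=-\ind(P,F)$, so the index vanishes. In dimension four, $\overline{F_0}$ is unitarily equivalent to $F_0$, and the contributions of $D$ and $\overline D$ add up.

\medskip

\noindent{\bf Problem.} Is pure point spectrum generic in $\ell^\infty(\ZZ^2)$ or $\ell^\infty(\ZZ^3)$? By the proof of Theorem~\ref{thm2}, a positive answer would imply that a gap can be opened at any given energy by an arbitrarily small change of any given potential.

\section{A criterion for singular spectrum} \label{sec5}

Theorem~\ref{thm2} does not say whether the continuous spectrum is singular. To decide this in some cases, we use a lattice version of the many-barriers argument of \cite[Section~5]{JNS}. Criteria of this kind go back to \cite{SS,KMP}; see \cite{Stolz} for higher dimensions. We ask only for singular spectrum, not for square-summable solutions, and so we need no bound on the distance between consecutive barriers. This freedom is essential in Section~\ref{sec6}.

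\begin{theo} \label{thm5}
Let $d\ge1$, $V\in\ell^\infty(\ZZ^d)$, $\lambda>0$, and let $I$ be a bounded open interval. Suppose that there are integers $R_k\to\infty$ such that, for all $k$ and all $E\in I$, the restriction of $H_V-E$ to
\[
S_k=\{x:R_k\le|x|\le3R_k\}
\]
is at least $\lambda$. Then on $I$ all spectral measures of $H_V$ are concentrated on a set of Hausdorff dimension zero.
\end{theo}

\noindent{\em Proof:} With respect to every spectral measure, almost every $E$ admits a non-zero, polynomially bounded solution of $H_V\psi=E\psi$ \cite{Ber}. Fix such an $E\in I$ and such a $\psi$.

On $S_k$, the solution is obtained by applying the inverse of the restricted operator to a function which is supported on $|x|\in\{R_k,3R_k\}$ and is polynomially bounded in $R_k$. By Lemma~\ref{lemCT}, there are $C$ and $n$, depending on $\psi$, such that
\[
|\psi(x)|\le CR_k^ne^{-\gamma R_k}\qquad\mbox{for }|x|=2R_k+1.
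\]
Here $\gamma$ depends only on $\lambda$ and $d$.

Let $H_k$ be the restriction of $H_V$ to $\{|x|\le2R_k\}$. The restriction of $\psi$ to this ball is an approximate eigenvector of $H_k$, and its norm is bounded below for large $k$. Hence, for all large $k$,
\[
E\in N_k:=\{E':\dist(E',\sigma(H_k))\le e^{-\gamma R_k/2}\}.
\]
The set $N_k$ is a union of at most $(4R_k+1)^d$ intervals of length $2e^{-\gamma R_k/2}$. Therefore $\bigcup_m\bigcap_{k\ge m}N_k$ has Hausdorff dimension zero. \hfill$\Box$

\section{Potentials with an interval of singular continuous spectrum} \label{sec6}

We finally show that a stable interval survives the insertion of sufficiently sparse barriers. The result applies in particular to $V=0$, and then all potentials involved are as small as we like.

\begin{theo} \label{thm6}
Let $d\ge4$, let $V$ be uniformly recurrent, $E_0=\inf\sigma(H_V)$ and $\varepsilon>0$. There are an open ball ${\cal O}\subset\ell^\infty(\ZZ^d)$, with centre within distance $\varepsilon$ of $V$, and an open interval $I\ni E_0$ such that

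(a) $I\subset\sigma(H_U)$ for all $U\in\cal O$,

(b) for all $U\in\cal O$, the spectral measures of $H_U$ on $I$ are concentrated on a set of Hausdorff dimension zero,

(c) for generic $U\in\cal O$, the spectrum of $H_U$ in $I$ is purely singular continuous.
\end{theo}

\noindent{\em Proof:} Take $V'$ and $\varepsilon'$ from Theorem~\ref{thm3}. The set ${\cal B}=\{W:\|W\|_\infty\le\varepsilon'/2\}$ is compact in the product topology. For $W\in\cal B$, the energy $E_0$ is an interior point of $\sigma(H_{V'+W})$ and so belongs to the essential spectrum.

Put $R_1=1$ and suppose that $R_k$ has been chosen. For every $W\in\cal B$ there is a unit vector $\phi$, with finite support in $\{|x|>3R_k\}$, such that
\begin{equation} \label{eqquasi}
\|(H_{V'+W}-E_0)\phi\|<1/k.
\end{equation}
For fixed $\phi$, this condition on $W$ is open in the product topology. Hence finitely many vectors $\phi$ serve for all of $\cal B$. Choose $R_{k+1}$ so large that they are all supported in $\{|x|<R_{k+1}\}$.

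With $S_k$ as in Theorem~\ref{thm5}, define
\[
V''=V+\varepsilon\ \mbox{ on }\bigcup_kS_k,\qquad V''=V'\ \mbox{ elsewhere}.
\]
The vectors $\phi$ vanish on all the $S_k$, so (\ref{eqquasi}) remains true with $V''$ in place of $V'$. Thus $E_0\in\sigma(H_{V''+W})$ for all $W\in\cal B$.

Let $r=\min\{\varepsilon,\varepsilon'\}/4$, let $\cal O$ be the open ball of radius $r$ around $V''$, and let $I=(E_0-r,E_0+r)$. Adding constants to $W$ gives (a).

For $U\in\cal O$ and $E\in I$, the restriction of $H_U-E$ to $S_k$ is at least $\varepsilon-2r\ge\varepsilon/2$, because $H_V\ge E_0$. So (b) follows from Theorem~\ref{thm5}.

By (a) and Theorem~\ref{thm2}, $H_U$ has no eigenvalue in $I$ for generic $U\in\cal O$. Together with (b), this gives (c). \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AM} M.~Aizenman and S.~Molchanov: Localization at large disorder and at extreme energies: an elementary derivation, {\it Comm.\ Math.\ Phys.}~{\bf 157} (1993), 245--278.

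\bibitem{AS} M.~F.~Atiyah and I.~M.~Singer: The index of elliptic operators III, {\it Ann.\ of Math.}~{\bf 87} (1968), 546--604.

\bibitem{AD} A.~Avila and D.~Damanik: Pure point spectrum is generic, arXiv:2606.12121.

\bibitem{BCH} J.~M.~Barbaroux, J.-M.~Combes and P.~D.~Hislop: Localization near band edges for random Schr\"odinger operators, {\it Helv.\ Phys.\ Acta}~{\bf 70} (1997), 16--43.

\bibitem{Ber} Yu.~M.~Berezanskii: Expansions in Eigenfunctions of Selfadjoint Operators, Amer.\ Math.\ Soc., Providence, 1968.

\bibitem{CdV1} Y.~Colin de Verdi\`ere: Construction de laplaciens dont une partie finie du spectre est donn\'ee, {\it Ann.\ Sci.\ \'Ecole Norm.\ Sup.}~{\bf 20} (1987), 599--615.

\bibitem{CdV2} Y.~Colin de Verdi\`ere: Sur un nouvel invariant des graphes et un crit\`ere de planarit\'e, {\it J.\ Combin.\ Theory Ser.~B}~{\bf 50} (1990), 11--21.

\bibitem{CT} J.-M.~Combes and L.~Thomas: Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, {\it Comm.\ Math.\ Phys.}~{\bf 34} (1973), 251--270.

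\bibitem{DFG} D.~Damanik, J.~Fillman and A.~Gorodetski: Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum, {\it Ann.\ Henri Poincar\'e}~{\bf 20} (2019), 1393--1402.

\bibitem{DMS} R.~del Rio, N.~Makarov and B.~Simon: Operators with singular continuous spectrum II. Rank one operators, {\it Comm.\ Math.\ Phys.}~{\bf 165} (1994), 59--67.

\bibitem{Furst} H.~Furstenberg: Recurrence in Ergodic Theory and Combinatorial Number Theory, Princeton University Press, 1981.

\bibitem{GJK} M.~Golterman, K.~Jansen and D.~B.~Kaplan: Chern--Simons currents and chiral fermions on the lattice, {\it Phys.\ Lett.~B}~{\bf 301} (1993), 219--223.

\bibitem{Gordon} A.~Ya.~Gordon: Pure point spectrum under 1-parameter perturbations and instability of Anderson localization, {\it Comm.\ Math.\ Phys.}~{\bf 164} (1994), 489--505.

\bibitem{JL} V.~Jak\v{s}i\'c and Y.~Last: Spectral structure of Anderson type Hamiltonians, {\it Invent.\ Math.}~{\bf 141} (2000), 561--577.

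\bibitem{JNS} J.~Janas, S.~Naboko and G.~Stolz: Decay bounds on eigenfunctions and the singular spectrum of unbounded Jacobi matrices, {\it Int.\ Math.\ Res.\ Not.} (2009), 736--764.

\bibitem{KPS} I.~Kachkovskiy, L.~Parnovski and R.~Shterenberg: Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators, arXiv:2610.00733.

\bibitem{KMP} W.~Kirsch, S.~Molchanov and L.~Pastur: The one-dimensional Schr\"odinger operator with unbounded potential: the pure point spectrum, {\it Funct.\ Anal.\ Appl.}~{\bf 24} (1990), 176--186.

\bibitem{Kitaev} A.~Kitaev: Periodic table for topological insulators and superconductors, {\it AIP Conf.\ Proc.}~{\bf 1134} (2009), 22--30.

\bibitem{Kubota} Y.~Kubota: Controlled topological phases and bulk-edge correspondence, {\it Comm.\ Math.\ Phys.}~{\bf 349} (2017), 493--525.

\bibitem{LW} K.~Li and R.~Willett: Low-dimensional properties of uniform Roe algebras, {\it J.\ London Math.\ Soc.}~{\bf 97} (2018), 98--124.

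\bibitem{OT} R.~Oliveira and B.~M.~Terhal: The complexity of quantum spin systems on a two-dimensional square lattice, {\it Quantum Inf.\ Comput.}~{\bf 8} (2008), 900--924.

\bibitem{Poschel} J.~P\"oschel: Examples of discrete Schr\"odinger operators with pure point spectrum, {\it Comm.\ Math.\ Phys.}~{\bf 88} (1983), 447--463.

\bibitem{Price} H.~M.~Price: Four-dimensional topological lattices through connectivity, {\it Phys.\ Rev.~B}~{\bf 101} (2020), 205141.

\bibitem{PSB} E.~Prodan and H.~Schulz-Baldes: Bulk and Boundary Invariants for Complex Topological Insulators, Springer, 2016.

\bibitem{Simon} B.~Simon: Operators with singular continuous spectrum I. General operators, {\it Ann.\ of Math.}~{\bf 141} (1995), 131--145.

\bibitem{SS} B.~Simon and T.~Spencer: Trace class perturbations and the absence of absolutely continuous spectra, {\it Comm.\ Math.\ Phys.}~{\bf 125} (1989), 113--125.

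\bibitem{Stolz} G.~Stolz: Localization for Schr\"odinger operators with effective barriers, {\it J.\ Funct.\ Anal.}~{\bf 146} (1997), 416--429.

\end{thebibliography}
\end{document}
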